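\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Busemann curvature of the Kobayashi metric and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded convex domain in $\C^n$ whose Kobayashi distance is nonpositively curved in the sense of Busemann is biholomorphic to the unit ball. This is the complex counterpart of the Kelly--Straus theorem on Hilbert geometries. No regularity of the boundary or of the metric is assumed, and any upper curvature bound on one nonempty open subset suffices. We also show that a strongly pseudoconvex domain with $C^3$ boundary and such a bound near the boundary is covered by the ball, and that in dimension at least two the Teichm\"uller metric has no upper curvature bound on any nonempty open set.
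\end{abstract}

\maketitle

\section{Introduction}

On a hyperbolic Riemann surface the Kobayashi metric is the Poincar\'e metric, so it has constant negative curvature. In dimension $n\geq2$ it is only a Finsler metric, and in general it is not smooth. It still shows many features of negative curvature. For instance, the Kobayashi distance of a strongly pseudoconvex domain is Gromov hyperbolic \cite{BB}, and two points of a bounded strictly convex domain are joined by a unique geodesic \cite{NZ}. It is natural to ask when it is nonpositively curved in the sense of H. Busemann \cite{Bus}, whose definition needs no smoothness.

Two classical theorems answer this question for related distances. P. Kelly and E. Straus \cite{KS} proved that the Hilbert distance of a bounded convex domain in $\R^n$ is nonpositively curved only for ellipsoids. H. Masur \cite{Mas} proved that the Teichm\"uller distance is not nonpositively curved.

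For the Kobayashi distance, the results known to us start from a smooth metric. S. Ivanov and A. Lytchak \cite{IL} showed that a smooth Finsler metric of nonpositive Busemann curvature is a Berwald metric. By the work of L. Lempert \cite{Lem1}, this applies to smoothly bounded strongly convex domains. The ball has been characterized by the hypothesis that an intrinsic metric is smooth and Hermitian, K\"ahler or K\"ahler--Berwald by B. Wong \cite{Won}, C. Stanton \cite{Sta}, H. Gaussier and A. Zimmer \cite{GZ}, R. X. Dong, R. Wang and B. Wong \cite{DWW}, and X. Ge and X. Zhou \cite{GeZ}. On a general convex or strongly pseudoconvex domain no such smoothness is available, and as far as we know the question has remained open there. We answer it for both classes.

\bigskip
We work with a condition that is weaker than nonpositive curvature.

\begin{defn}\label{def}
Let $U$ be an open subset of a metric space $(X,d)$. We say that $d$ has \emph{curvature bounded above} on $U$ if every point of $U$ has a neighbourhood $V$ and a constant $C\geq0$ such that
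\begin{equation}\label{bus}
d\big(\gamma_1(\tfrac12),\gamma_2(\tfrac12)\big)\leq\tfrac12\,d\big(\gamma_1(1),\gamma_2(1)\big)+C\big(L(\gamma_1)+L(\gamma_2)\big)^3
\end{equation}
for all geodesics $\gamma_1,\gamma_2:[0,1]\to V$ with $\gamma_1(0)=\gamma_2(0)$. Here $L$ denotes length.
\end{defn}

\begin{rmk}
The case $C=0$ is Busemann's nonpositive curvature. By comparison with the sphere, a locally $\mathrm{CAT}(\kappa)$ space has curvature bounded above, whatever the value of $\kappa$. In particular this holds for every smooth Riemannian manifold.
\end{rmk}

The main step is a local theorem. We write $K_X$ for the Kobayashi distance of $X$, $k_X$ for the Kobayashi metric, and $F_X$ for the convexification of $k_X$; see Section~2. All manifolds are connected and have dimension $n\geq2$.

\begin{thm}\label{local}
Let $X$ be a taut complex manifold, and let $U\subset X$ be an open set on which $F_X$ is locally Lipschitz and $K_X$ has curvature bounded above. Let $x_0\in U$. Suppose that some nonzero vector at $x_0$ has a neighbourhood in $TX$ consisting of vectors tangent to complex geodesics. Then, near $x_0$, $F_X$ is the norm of a smooth K\"ahler metric of constant holomorphic sectional curvature $-4$.
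\end{thm}

It gives the analogue of the Kelly--Straus theorem.

\begin{thm}\label{convex}
Let $X$ be a convex domain in $\C^n$ containing no complex line or, more generally, a taut complex manifold whose Carath\'eodory and Kobayashi metrics coincide. The following are equivalent:

$(1)$ $K_X$ has curvature bounded above on some nonempty open set;

$(2)$ $(X,K_X)$ is nonpositively curved in the sense of Busemann;

$(3)$ $(X,K_X)$ is a $\mathrm{CAT}(-1)$ space;

$(4)$ $X$ is biholomorphic to the unit ball.
\end{thm}

\begin{exam}
For $\epsilon>0$, the domain $\{|z_1|^2+|z_2|^2+\epsilon|z_2|^4<1\}$ is strongly convex, Gromov hyperbolic and uniquely geodesic. It is circular and not linearly equivalent to the ball, so it is not biholomorphic to the ball. Hence its Kobayashi distance has no upper curvature bound on any nonempty open set, however small $\epsilon$ is.
\end{exam}

Theorem \ref{local} needs complex geodesics only in an open set of directions. It therefore applies without convexity.

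\begin{thm}\label{spsc}
Let $\Omega\subset\C^n$ be a bounded strongly pseudoconvex domain with $C^3$ boundary. Then $K_\Omega$ has curvature bounded above outside some compact set if and only if the universal cover of $\Omega$ is biholomorphic to the unit ball.
\end{thm}

\bigskip
The last application concerns the Teichm\"uller space $\mathcal T_{g,m}$ of surfaces of genus $g$ with $m$ punctures. Its Kobayashi distance is the Teichm\"uller distance \cite{Roy2,EK}. Masur's proof uses the behaviour of geodesic rays at infinity. We show that the failure already occurs in arbitrarily small balls.

\begin{cor}\label{teich}
If $3g-3+m\geq2$, then the Teichm\"uller distance on $\mathcal T_{g,m}$ does not have curvature bounded above on any nonempty open set.
\end{cor}

Three ideas in the proofs come from earlier work. Comparing two geodesics for both signs of the time parameter is the idea of \cite{IL}, where it is applied to Jacobi fields. We have no Jacobi fields, and use a functional equation for the second derivatives of complex geodesics instead. Attaching a parallel Riemannian metric to a Berwald metric is due to Z. Szab\'o \cite{Sza}. The map from the ball in Section~4 is Lempert's circular representation \cite{Lem1}.

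\section{Preliminaries}

\subsection{Notations}\

(1) $\D$ is the unit disc and $\B^n$ is the unit ball. For a domain $\Omega\subset\C^n$, $\delta_\Omega(z)$ is the Euclidean distance from $z$ to $\partial\Omega$.

(2) For $v\in\C^n$ we put $\partial_v=\sum v_j\,\partial/\partial z_j$ and $\bar\partial_v=\sum\bar v_j\,\partial/\partial\bar z_j$. Hermitian forms are complex linear in the first variable.

(3) A \emph{geodesic} in $(X,d)$ is a map $\gamma$ from an interval to $X$ such that $d(\gamma(s),\gamma(t))=c|s-t|$ for some constant $c\geq0$.

\subsection{The Kobayashi metric}\

The Kobayashi and Carath\'eodory metrics of a complex manifold $X$ are
\begin{align*}
k_X(x;v)&=\inf\{|\xi|:\ f\in\operatorname{Hol}(\D,X),\ f(0)=x,\ df_0(\xi)=v\},\\
c_X(x;v)&=\sup\{|df_x(v)|:\ f\in\operatorname{Hol}(X,\D),\ f(x)=0\}.
\end{align*}
Let $F_X(x;\cdot)$ be the largest seminorm bounded by $k_X(x;\cdot)$. Then $c_X\leq F_X\leq k_X$. The Kobayashi distance $K_X$ is the length distance of $k_X$ \cite{Roy1}, and also that of $F_X$ \cite{Kob}. In this normalization $K_\D(0,r)=\operatorname{artanh}r$, and $k_{\B^n}$ is the norm of a K\"ahler metric with holomorphic sectional curvature $-4$ and sectional curvatures in $[-4,-1]$.

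Suppose that $X$ is taut. Then $K_X$ induces the topology of $X$, the infimum defining $k_X$ is attained, and $F_X$ is a continuous family of norms; see \cite{Roy1,JP}. Hence, in a chart around a point $x$ and for $y,z$ near $x$,
\begin{equation}\label{upper}
K_X(y,z)\leq\int_0^1F_X\big(y+s(z-y);z-y\big)\,ds,
\end{equation}
and
\begin{equation}\label{limit}
\frac{K_X(y,z)}{F_X(x;z-y)}\longrightarrow1\qquad\text{as }y,z\to x,\ y\neq z.
\end{equation}

\begin{thm}[\cite{Bar,Lem1,Lem2}; see also \cite{JP}]\label{lempert}
A convex domain $\Omega\subset\C^n$ containing no complex line is taut and satisfies $c_\Omega=k_\Omega$.
\end{thm}

The following lemma is known. We recall the short proofs.

\begin{lemma}\label{lip}
The function $F_X$ is locally Lipschitz on $TX$ in each of the following cases:

$(1)$ $X$ is taut and $c_X=k_X$;

$(2)$ $X$ is a bounded strongly pseudoconvex domain with $C^2$ boundary;

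$(3)$ $X$ is a Teichm\"uller space $\mathcal T_{g,m}$.
\end{lemma}

\begin{proof}
Each $F_X(x;\cdot)$ is a norm. So it is enough to prove that
\begin{equation}\label{lipschitz}
F_X(y;v)\leq(1+C_0|y-x|)\,F_X(x;v)
\end{equation}
for $x,y$ in a small coordinate ball.

(1) If $f\in\operatorname{Hol}(X,\D)$ and $f(y)=0$, the Cauchy estimates give $|df_y(v)|\leq|df_x(v)|+C|y-x||v|$. Now use $|df_x(v)|\leq c_X(x;v)$ and $|v|\leq C'c_X(x;v)$.

(2) Let $\rho$ be a plurisubharmonic defining function, and let $\varphi\in\operatorname{Hol}(\D,X)$ with $\varphi(0)=x$. By the Cauchy estimates there are $r_0,c_0>0$, independent of $\varphi$ and $x$, with $\rho\circ\varphi\leq-c_0$ on $\{|\zeta|\leq r_0\}$. The maximum principle gives $\rho(\varphi(\zeta))\leq-c_0\log|\zeta|/\log r_0$ for $r_0\leq|\zeta|<1$. Thus $\delta_X(\varphi(\zeta))\geq c_1(1-|\zeta|)$ on $\D$ for some $c_1>0$. If $r=1-|y-x|/c_1>0$, then $\zeta\mapsto\varphi(r\zeta)+y-x$ maps $\D$ into $X$. Hence $k_X(y;\cdot)\leq r^{-1}k_X(x;\cdot)$, and the same inequality follows for $F_X$.

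(3) Let $\pi$ be the projection from the open unit ball of Beltrami differentials onto $X$. It is holomorphic and has local holomorphic sections $s$, and
$$F_X(x;v)=k_X(x;v)=\inf\left\{\left\|\frac{\nu}{1-|s(x)|^2}\right\|_\infty:\ d\pi_{s(x)}(\nu)=v\right\};$$
see \cite{Hub}. If $\nu$ is admissible for $(x;v)$, then $\nu+ds_y\big(v-d\pi_{s(y)}(\nu)\big)$ is admissible for $(y;v)$, and it differs from $\nu$ by $O(|y-x|\,\|\nu\|_\infty)$.
\end{proof}

\subsection{Complex geodesics}

\begin{defn}
A \emph{complex geodesic} of a taut manifold $X$ is a holomorphic map $\varphi:\D\to X$ that is an isometric embedding for the Kobayashi distances. A nonzero vector $v\in T_xX$ is \emph{tangent} to $\varphi$ if $\varphi(0)=x$ and $v=F_X(x;v)\varphi'(0)$.
\end{defn}

By \eqref{limit}, every complex geodesic satisfies $F_X(\varphi(0);\varphi'(0))=1$. By tautness, a sequence of complex geodesics whose centres converge in $X$ has a subsequence converging to a complex geodesic.

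\begin{lemma}\label{exist}
If $X$ is taut, $v\neq0$ and $c_X(x;v)=k_X(x;v)$, then $v$ is tangent to a complex geodesic.
\end{lemma}

\begin{proof}
There are $\varphi\in\operatorname{Hol}(\D,X)$ and $f\in\operatorname{Hol}(X,\D)$ with $\varphi(0)=x$, $v=k_X(x;v)\varphi'(0)$, $f(x)=0$ and $(f\circ\varphi)'(0)=1$. The Schwarz lemma gives $f\circ\varphi=\mathrm{id}$. Since neither map increases distances, $\varphi$ is isometric.
\end{proof}

\subsection{Norms and Lipschitz functions}\

The unit ball of a norm on $\C^n=\R^{2n}$ contains a unique ellipsoid of maximal volume, its \emph{John ellipsoid}. By uniqueness, every real linear isometry between two norms is also an isometry between the inner products defined by their John ellipsoids. Multiplication by $i$ is an isometry of a complex norm. So for a complex norm this inner product is the real part of a Hermitian form, which we call the \emph{John form} of the norm.

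\begin{lemma}\label{integral}
Let $u$ be a locally Lipschitz function on an open subset of $\R^N$, and let $Z_1,\dots,Z_m$ be continuous vector fields with $du(Z_j)=0$ almost everywhere. Then $u$ is constant along every $C^1$ curve $c$ such that $c'(t)=\sum f_j(t)Z_j(c(t))$ with continuous functions $f_j$.
\end{lemma}

\begin{proof}
Let $u_\epsilon=u*\chi_\epsilon$ be a mollification. Then
$$(du_\epsilon)_y\big(Z_j(y)\big)=\int du_{y'}\big(Z_j(y)-Z_j(y')\big)\,\chi_\epsilon(y-y')\,dy',$$
which tends to $0$ locally uniformly. So $(u_\epsilon\circ c)'\to0$ uniformly on compact intervals.
\end{proof}

\section{Local rigidity of the Kobayashi metric}

In this section we prove Theorem \ref{local}. Write $F=F_X$ and $K=K_X$. After shrinking $U$, we may assume that it is a coordinate ball around $x_0$, that \eqref{bus} holds for geodesics in $U$ with a fixed constant, and that \eqref{lipschitz} holds on $U$. We may also fix an open Euclidean ball $B\subset\C^n\setminus\{0\}$ such that every $(x,v)\in U\times B$ is tangent to a complex geodesic.

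If $(x,v)\in U\times B$ is tangent to $\varphi$, we call
$$a=F(x;v)^2\varphi''(0)\in\C^n$$
an \emph{acceleration} of $(x,v)$. The curve $\gamma(t)=\varphi\big(\tanh(F(x;v)t)\big)$, $t\in\R$, is then a geodesic, and
\begin{equation}\label{taylor}
\gamma(t)=x+tv+\tfrac12t^2a+O(|t|^3).
\end{equation}
We do not know yet that $a$ is determined by $(x,v)$. The curvature bound is used only in the first lemma.

\begin{lemma}\label{basic}
Let $x\in U$, let $v\neq w$ be in $B$, and put $e=v-w$. If $a$ and $a'$ are accelerations of $(x,v)$ and $(x,w)$, then
\begin{equation}\label{key}
F(x;e)\leq\int_0^1F\Big(x+t(w+se);\ e+\tfrac t2(a-a')\Big)\,ds+O(t^2)
\end{equation}
as $t\to0$ through real values of either sign.
\end{lemma}

\begin{proof}
Let $\gamma_v$ and $\gamma_w$ be the corresponding geodesics, and put
$$q(t)=\frac{K(\gamma_v(t),\gamma_w(t))}{|t|}.$$
By \eqref{limit} and \eqref{taylor}, $q(t)\to F(x;e)$ as $t\to0$. Applying \eqref{bus} to the geodesics $s\mapsto\gamma_v(st)$ and $s\mapsto\gamma_w(st)$, we get $q(t/2)\leq q(t)+C't^2$ for small $t\neq0$. Iteration gives
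$$F(x;e)=\lim_{j\to\infty}q(2^{-j}t)\leq q(t)+\tfrac43C't^2.$$
On the other hand, by \eqref{upper} and \eqref{taylor},
$$q(t)\leq\int_0^1F\Big(x+t(w+se)+O(t^2);\ e+\tfrac t2(a-a')+O(t^2)\Big)\,ds.$$
Since $F$ is locally Lipschitz, \eqref{key} follows.
\end{proof}

\begin{lemma}\label{unique}
Every $(x,v)\in U\times B$ has exactly one acceleration $a(x,v)$. The map $a$ is continuous, and $a(x,\lambda v)=\lambda^2a(x,v)$ whenever $\lambda\in\C$ and $v,\lambda v\in B$.
\end{lemma}

\begin{proof}
Fix $x$, and let $M=\sup_{w\in B}|w|$. Let $e\neq0$ be a point at which the norm $F(x;\cdot)$ is differentiable, and let $p_e$ be its real differential there. Note that $p_{\tau e}=p_e$ for $\tau>0$. If $v,w\in B$ and $v-w=e$, then \eqref{key} and \eqref{lipschitz} give
$$F(x;e)\leq(1+C_0M|t|)\Big(F(x;e)+\tfrac t2\,p_e(a-a')\Big)+o(|t|).$$
Using both signs of $t$, we obtain
\begin{equation}\label{alip}
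|p_e(a-a')|\leq2C_0M\,F(x;e).
\end{equation}

Now let $a_1,a_2$ be accelerations of $(x,v)$, and let $e\neq0$ be any point of differentiability. For small $\tau>0$, the vector $w=v-\tau e$ lies in $B$ and has some acceleration $a'$. Applying \eqref{alip} to $a_1$ and to $a_2$, with $\tau e$ in place of $e$, we get
$$|p_e(a_1-a_2)|\leq4C_0M\tau F(x;e).$$
Let $\tau\to0$. Then $p_e(a_1-a_2)=0$ for almost every $e$. By Lemma \ref{integral}, the norm $F(x;\cdot)$ is constant along the line $\R(a_1-a_2)$. Therefore $a_1=a_2$.

Continuity follows from this uniqueness and the compactness of complex geodesics with converging centres. Finally, if $v$ is tangent to $\varphi$, then $\lambda v$ is tangent to $\zeta\mapsto\varphi(\lambda\zeta/|\lambda|)$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{quadratic}
There are symmetric complex bilinear maps $\Gamma_x:\C^n\times\C^n\to\C^n$, depending continuously on $x\in U$, such that $a(x,v)=-\Gamma_x(v,v)$ on $U\times B$. Moreover, for almost every $(x,e)\in U\times\C^n$,
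\begin{equation}\label{horizontal}
dF_{(x,e)}\big(w,-\Gamma_x(w,e)\big)=0\qquad\text{for all }w\in\C^n.
\end{equation}
\end{lemma}

\begin{proof}
By the theorems of Rademacher and Fubini, for almost every $x\in U$ there is a set $E\subset\C^n\setminus\{0\}$ of full measure such that $F$ is differentiable at $(x,e)$ for all $e\in E$. Fix such an $x$, and write $a(v)=a(x,v)$ and
$$dF_{(x,e)}(h,u)=b_e(h)+p_e(u).$$
By homogeneity, $F$ is also differentiable at $(x,\tau e)$ for $\tau>0$, with $b_{\tau e}=\tau b_e$ and $p_{\tau e}=p_e$.

If $v,w\in B$ and $e=v-w\in E$, the right side of \eqref{key} equals
$$F(x;e)+\tfrac t2\Big(b_e(v+w)+p_e\big(a(v)-a(w)\big)\Big)+o(|t|).$$
Since $t$ takes both signs, the coefficient of $t$ vanishes. Replacing $e$ by $\tau e$, we obtain the functional equation
\begin{equation}\label{functional}
p_e\big(a(w+\tau e)-a(w)\big)=-\tau\,b_e(2w+\tau e)
\end{equation}
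for $e\in E$, $\tau>0$ and $w,w+\tau e\in B$.

Let $a_\epsilon$ be the convolution of $a$ with an even mollifier, defined on a smaller concentric ball. The right side of \eqref{functional} is affine in $w$, so $a_\epsilon$ also satisfies \eqref{functional}. Letting $\tau\to0$ gives
$$p_e\big(Da_\epsilon(w)e\big)=-2b_e(w),$$
where $D$ is the real derivative. Differentiate twice in $w$. For all $w,u,u'$, the real linear map $A=D^3a_\epsilon(w)(u,u',\cdot)$ satisfies
$$p_e(Ae)=0,\qquad e\in E.$$
By Lemma \ref{integral}, the maps $\exp(tA)$ are isometries of $F(x;\cdot)$. So $A$ is skew-symmetric for the real part $\langle\cdot,\cdot\rangle$ of the John form. Thus, for fixed $w$ and $u$, the trilinear form
$$(u',e,e')\longmapsto\big\langle D^3a_\epsilon(w)(u,u',e),e'\big\rangle$$
is symmetric in its first two variables and skew-symmetric in its last two. Such a form is zero. Hence $D^3a_\epsilon=0$, and in the limit $a$ is a real polynomial map of degree at most two on $B$.

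By Lemma \ref{unique}, $a(\lambda v)=\lambda^2a(v)$ for complex $\lambda$ near $1$. So $a$ contains only monomials of bidegree $(2,0)$, that is, $a(v)=-\Gamma_x(v,v)$ with $\Gamma_x$ symmetric and complex bilinear. Substituting this in \eqref{functional} and letting $\tau\to0$, we find $p_e(\Gamma_x(w,e))=b_e(w)$ for $w\in B$. Both sides are real linear in $w$, which proves \eqref{horizontal}.

So far $x$ was in a set of full measure. Since $a$ is continuous on $U\times B$ and the quadratic maps form a finite-dimensional space, $\Gamma_x$ exists for every $x\in U$ and is continuous in $x$.
\end{proof}

We regard $\Gamma$ as a connection on $U$. Parallel transport along a $C^1$ curve $c$ is given by the linear equation
$$e'(t)=-\Gamma_{c(t)}\big(c'(t),e(t)\big),$$
which has continuous coefficients. Let $g_x$ be the John form of $F(x;\cdot)$.

\begin{lemma}\label{kahler}
Parallel transport preserves $F$ and $g$. The metric $g$ is of class $C^1$, and for constant vectors $u,v,z$,
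\begin{equation}\label{dg}
\partial_ug(v,z)=g\big(\Gamma(u,v),z\big),\qquad\bar\partial_ug(v,z)=g\big(v,\Gamma(u,z)\big).
\end{equation}
In particular, $g$ is K\"ahler and $\Gamma$ is its Levi-Civita connection.
\end{lemma}

\begin{proof}
Apply Lemma \ref{integral} to $F$ and the vector fields $\big(w_j,-\Gamma_x(w_j,e)\big)$ on $U\times\C^n$, where $w_1,\dots,w_{2n}$ is a real basis. By \eqref{horizontal}, parallel transport preserves $F$. It is complex linear, so it preserves the John form $g$.

Transport along the segment from $x$ to $y$ tends to the identity as $y\to x$, so $g$ is continuous. Transport from $x$ to $x+tu$ equals $I-t\,\Gamma_x(u,\cdot)+o(t)$. Hence $g(v,z)$ has the directional derivative
$$g\big(\Gamma(u,v),z\big)+g\big(v,\Gamma(u,z)\big)$$
in the real direction $u$. This is continuous in $x$, so $g$ is $C^1$. Its complex linear and conjugate linear parts in $u$ give \eqref{dg}. The symmetry of $\Gamma$ is the K\"ahler condition.
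\end{proof}

Next we use that the complex geodesics have constant curvature. This yields a second order equation for $g$.

\begin{lemma}\label{regular}
The metric $g$ is of class $C^{2,\alpha}$ for every $\alpha<1$, and
\begin{equation}\label{curvature}
(\bar\partial_v\Gamma)_x(v,v)=2F(x;v)^2\,v,\qquad(x,v)\in U\times B.
\end{equation}
\end{lemma}

\begin{proof}
Fix $v\in B$, and let $x$ range over a compact subset of $U$. Let $(x,v)$ be tangent to $\varphi$, and put $\lambda=F(x;v)$. Since $\varphi$ is isometric, it maps a disc of fixed radius around $0$ into a fixed compact subset of $U$. By the Cauchy estimates, all the error terms below are uniform in $x$.

For small $\zeta$, the map $\chi(\eta)=\varphi\big((\zeta+\eta)/(1+\bar\zeta\eta)\big)$ is a complex geodesic with
$$\chi'(0)=(1-|\zeta|^2)\varphi'(\zeta),\qquad\chi''(0)=(1-|\zeta|^2)^2\varphi''(\zeta)-2\bar\zeta(1-|\zeta|^2)\varphi'(\zeta),$$
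and $(\chi(0),\lambda\chi'(0))\in U\times B$. Lemma \ref{quadratic} gives $\chi''(0)=-\Gamma_{\chi(0)}(\chi'(0),\chi'(0))$. In terms of $\psi(\zeta)=\varphi(\lambda\zeta)$, this says that
\begin{equation}\label{ode}
\psi''+\Gamma_\psi(\psi',\psi')=\frac{2\lambda^2\bar\zeta}{1-\lambda^2|\zeta|^2}\,\psi'
\end{equation}
near $0$. By \eqref{dg} and \eqref{ode}, the real function $(1-\lambda^2|\zeta|^2)^2g_\psi(\psi',\psi')$ is annihilated by $\partial/\partial\zeta$, so it is constant. With $h(y)=g_y(v,v)$, we get
\begin{equation}\label{along}
g_\psi(\psi',\psi')=h(x)\big(1+2\lambda^2|\zeta|^2\big)+O(|\zeta|^4).
\end{equation}

We now compare $\psi$ with the affine disc $y=x+\zeta v$. Put $a=\psi''(0)=-\Gamma_x(v,v)$ and $c=\frac12\psi'''(0)$. Then
$$\psi(\zeta)=y+\tfrac12\zeta^2a+O(|\zeta|^3),\qquad\psi'(\zeta)=v+\zeta a+\zeta^2c+O(|\zeta|^3).$$
Since $g$ is $C^1$,
\begin{align*}
g_\psi(\psi',\psi')={}&h(y)+2\re\big(\zeta\,g_y(a,v)\big)+|\zeta|^2g_x(a,a)\\
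&+\re\Big(\zeta^2\big(\partial_ah(x)+2g_x(c,v)\big)\Big)+o(|\zeta|^2),
\end{align*}
and by \eqref{dg},
$$g_y(a,v)=g_x(a,v)+\zeta\,g_x\big(\Gamma_x(v,a),v\big)-\bar\zeta\,g_x(a,a)+o(|\zeta|).$$
Average over the circle $|\zeta|=r$ and use \eqref{along}. The result is
$$\frac1{r^2}\left(\frac1{2\pi}\int_0^{2\pi}h(x+re^{i\theta}v)\,d\theta-h(x)\right)\longrightarrow g_x(a,a)+2\lambda^2h(x)$$
as $r\to0$, locally uniformly in $x$. The left side tends to $\partial_v\bar\partial_vh$ in the sense of distributions. Therefore, for every $v\in B$,
\begin{equation}\label{pde}
\partial_v\bar\partial_v\,g(v,v)=g\big(\Gamma(v,v),\Gamma(v,v)\big)+2F(\cdot\,;v)^2g(v,v)
\end{equation}
as distributions on $U$.

By \eqref{dg}, the distributions $\partial_k\bar\partial_lg_{i\bar j}$ are symmetric in $(i,k)$ and in $(j,l)$. So they are determined by the polynomial $v\mapsto\partial_v\bar\partial_vg(v,v)$, and hence by its values at finitely many suitable points of $B$. Thus each of them is a linear combination, with constant coefficients, of right sides of \eqref{pde}. In particular the Euclidean Laplacian $\Delta g_{i\bar j}$ is continuous, and $g\in C^{1,\alpha}$ by elliptic regularity \cite{GT}. Then $\Gamma\in C^\alpha$ by \eqref{dg}. Since $F$ is locally Lipschitz, $\Delta g_{i\bar j}\in C^\alpha$, and so $g\in C^{2,\alpha}$.

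Now $\Gamma$ is $C^1$, and we may apply $\partial/\partial\bar\zeta$ to \eqref{ode} at $\zeta=0$. This gives \eqref{curvature}.
\end{proof}

\bigskip
\textit{Proof of Theorem \ref{local}.}

By \eqref{dg}, the curvature tensor of $g$ is, up to sign,
$$R(u,v;w,z)=g\big((\bar\partial_w\Gamma)(u,v),z\big)=\partial_u\bar\partial_wg(v,z)-g\big(\Gamma(u,v),\Gamma(w,z)\big).$$
It is symmetric in $(u,v)$ and in $(w,z)$. Fix $x\in U$, and put
$$H(v)=\frac{R(v,v;v,v)}{g(v,v)^2}.$$
For $v\in B$, \eqref{curvature} gives $R(v,v;v,z)=2F(x;v)^2g(v,z)$ for all $z$. So $H(v)=2F(x;v)^2/g(v,v)$ on $B$, and differentiation in the variable $v$ yields
$$\bar\partial_zH(v)=\frac{2R(v,v;v,z)}{g(v,v)^2}-\frac{2R(v,v;v,v)\,g(v,z)}{g(v,v)^3}=0.$$
As $H$ is real, it is constant on $B$. Hence there is $\mu(x)>0$ such that
$$F(x;v)^2=\mu(x)\,g_x(v,v),\qquad R(v,v;v,v)=2\mu(x)\,g_x(v,v)^2$$
for $v\in B$. The second identity is polynomial in $v$, so it holds for all $v\in\C^n$.

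Parallel transport along a short segment keeps a given $v\in B$ inside $B$, and it preserves $F$ and $g$. Thus $\mu$ is constant on $U$. Multiplying $g$ by this constant, which does not change $\Gamma$, we may assume that $\mu=1$. Then $g$ has holomorphic sectional curvature $-4$. Polarizing this identity expresses $\Delta g_{i\bar j}$ as a smooth function of $g$ and its first derivatives, so $g$ is smooth by elliptic regularity.

Consequently $g$ is locally holomorphically isometric to the ball, and the holonomy group of $g$ at any $x\in U$ is the full unitary group of $g_x$; see \cite{KN}. By Lemma \ref{kahler}, $F(x;\cdot)$ is invariant under this group. Since $F(x;v)^2=g_x(v,v)$ for $v\in B$, the same equality holds for all $v$. \hfill$\square$

\section{Applications}

We first pass from the local statement to a global one when every direction is tangent to a complex geodesic.

\begin{thm}\label{global}
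Let $X$ be a taut complex manifold such that $F_X$ is locally Lipschitz and every nonzero tangent vector is tangent to a complex geodesic. If $K_X$ has curvature bounded above on some nonempty open set, then $X$ is biholomorphic to $\B^n$.
\end{thm}

\begin{proof}
Let $x$ be a point of that open set. By Theorem \ref{local}, there is a biholomorphism $\sigma$ from a small ball $\epsilon\B^n$ onto a neighbourhood of $x$, with $\sigma(0)=x$ and $\sigma^*F_X=k_{\B^n}$.

For a unit vector $u\in\C^n$, let $\varphi_u$ be a complex geodesic with $\varphi_u(0)=x$ and $\varphi_u'(0)=d\sigma_0(u)$. The curve $t\mapsto\varphi_u(\tanh t)$ minimizes length and has unit speed. So for small $t$ it is the Riemannian geodesic $t\mapsto\sigma((\tanh t)u)$. By the identity theorem, $\varphi_u(\zeta)=\sigma(\zeta u)$ for $|\zeta|<\epsilon$. In particular $\varphi_u$ is unique, and $\varphi_{e^{i\theta}u}(\zeta)=\varphi_u(e^{i\theta}\zeta)$. Hence
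$$\Psi(\zeta u)=\varphi_u(\zeta),\qquad\zeta\in\D,\quad|u|=1,$$
defines a map $\Psi:\B^n\to X$ that extends $\sigma$. It is continuous, by uniqueness and the compactness of complex geodesics.

We claim that $\Psi$ is holomorphic. Let $r\in[\epsilon,1]$ be the largest number such that $\Psi$ is holomorphic on $r\B^n$, and suppose that $r<1$. Fix a unit vector $u$, and consider
$$f(\zeta,\eta)=\Psi\big(\zeta(u+\eta)\big),\qquad\eta\in u^\perp\cong\C^{n-1}.$$
Choose a disc $\Delta$ around $r$ and a polydisc $P$ around $0$ such that $f(\Delta\times P)$ lies in a chart of $X$. Then $f$ is continuous, and holomorphic in $\zeta$. After shrinking $P$, it is holomorphic on $\Delta'\times P$ for some disc $\Delta'\subset\Delta$. The integral of $f$ over the boundary of a triangle in one of the variables $\eta_j$ is holomorphic in $\zeta$ and vanishes on $\Delta'$, so it vanishes on $\Delta$. By Morera's theorem $f$ is holomorphic in each variable, hence holomorphic on $\Delta\times P$. Thus $\Psi$ is holomorphic near every point of the sphere of radius $r$. This contradicts the choice of $r$ and proves the claim.

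Since each $\varphi_u$ is isometric,
$$K_X(x,\Psi(z))=\operatorname{artanh}|z|.$$
So $\Psi$ is proper, and it is a finite branched covering of $X$. The same formula shows that $\Psi^{-1}(x)=\{0\}$, and $d\Psi_0=d\sigma_0$ is invertible. Hence $\Psi$ has degree one and is a biholomorphism.
\end{proof}

\bigskip
\textit{Proof of Theorem \ref{convex}.}

By Theorem \ref{lempert}, we may assume that $X$ is taut and $c_X=k_X$. Lemmas \ref{lip} and \ref{exist} verify the hypotheses of Theorem \ref{global}, so (1) implies (4). The ball is complete and simply connected, with sectional curvatures at most $-1$, so (4) implies (3). The implications from (3) to (2) and from (2) to (1) are immediate. \hfill$\square$

\bigskip
For strongly pseudoconvex domains we need two known results.

\begin{thm}[Bracci--Forn{\ae}ss--Wold \cite{BFW}]\label{bfw}
Let $\Omega\subset\C^n$ be a bounded strongly pseudoconvex domain with $C^3$ boundary. There is $\epsilon>0$ such that $c_\Omega(z;v)=k_\Omega(z;v)$ whenever $\delta_\Omega(z)<\epsilon$ and $|v_N|<\epsilon|v_T|$. Here $v_N$ and $v_T$ are the complex normal and complex tangential components of $v$ at the boundary point nearest to $z$.
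\end{thm}

\begin{thm}[Gaussier--Zimmer \cite{GZ}]\label{gz}
Let $Y$ be a Stein manifold of dimension at least two, and let $A\subset Y$ be a compact set such that $Y\setminus A$ is connected. Let $g_0$ be a locally symmetric Hermitian metric on $Y\setminus A$ which is complete at infinity. Then $g_0$ extends to a complete locally symmetric Hermitian metric on $Y$.
\end{thm}

\textit{Proof of Theorem \ref{spsc}.}

If $\Omega$ is covered by the ball, then $K_\Omega$ is locally isometric to $K_{\B^n}$, so it is locally $\mathrm{CAT}(-1)$.

Conversely, suppose that $K_\Omega$ has curvature bounded above outside a compact set. The domain $\Omega$ is Stein and Kobayashi complete, hence taut \cite{JP}. Since $n\geq2$, its boundary is connected. So for small $\epsilon'>0$ the set $U=\{z\in\Omega:\delta_\Omega(z)<\epsilon'\}$ is connected, and $K_\Omega$ has curvature bounded above on $U$. By Theorem \ref{bfw} and Lemma \ref{exist}, the vectors tangent to complex geodesics contain an open subset of $TU$ that meets every fibre. By Lemma \ref{lip}, $F_\Omega$ is locally Lipschitz.

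Theorem \ref{local} now shows that, on $U$, $F_\Omega$ is the norm of a smooth K\"ahler metric $g_0$ of holomorphic sectional curvature $-4$. Since $K_\Omega$ is complete, every path in $U$ that leaves all compact subsets of $\Omega$ has infinite length. Thus $g_0$ is complete at infinity. By Theorem \ref{gz}, it extends to a complete locally symmetric Hermitian metric on $\Omega$. The curvature tensor of the extension is parallel, so its holomorphic sectional curvature is $-4$ everywhere. Therefore the universal cover of $\Omega$ is biholomorphic to $\B^n$ \cite{KN}. \hfill$\square$

\bigskip
\textit{Proof of Corollary \ref{teich}.}

The Teichm\"uller distance is complete and equals the Kobayashi distance, so $\mathcal T_{g,m}$ is taut. Every nonzero vector is tangent to a Teichm\"uller disc, which is a complex geodesic; see \cite{Hub}. By Lemma \ref{lip}, the metric is locally Lipschitz. If the curvature were bounded above on a nonempty open set, Theorem \ref{global} would make $\mathcal T_{g,m}$ biholomorphic to a ball. This is impossible, because the automorphism group of $\mathcal T_{g,m}$ is discrete when $3g-3+m\geq2$ \cite{Roy2,EK}. \hfill$\square$

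\begin{rmk}
The proof of Theorem \ref{local} uses both the Lipschitz property of $F_X$ and the existence of an open family of complex geodesics. We do not know whether every complete hyperbolic manifold whose Kobayashi distance has nonpositive Busemann curvature is covered by the ball.
\end{rmk}

\end{document}
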